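# Weak selection cannot maintain diversity in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured since the 1990s that parity-preserving branching annihilating random walk on $\mathbb Z$ dies out at small branching rate. In population genetics this says that weak balancing selection cannot maintain two types on a line. We prove both statements. More generally, we classify all small, finite-range, reflection-invariant perturbations of a one-dimensional voter model that keep the two constant states absorbing. Either the system coarsens diffusively, or one type takes over at linear speed. The perturbation need not be monotone, have a dual, or treat the two types equally.

## 1. Introduction

### 1.1 The problem and previous results

Pokalyuk and Wakolbinger [PW] ask when local balancing selection keeps two types alive in a structured population. In their limit of many parasites per host, a host is either pure (state $0$ or $1$) or carries a balanced mixture (state $\eta\in(0,1)$). Let $\bar y_i=\sum_j q(j-i)y_j$ be the mean state of the contacts of host $i$. Then $y_i$ jumps

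$$\text{to }1\text{ at rate }\bar y_i,\qquad \text{to }0\text{ at rate }1-\bar y_i,$$
$$0\to\eta\text{ at rate }2r\eta\bar y_i,\qquad 1\to\eta\text{ at rate }2r(1-\eta)(1-\bar y_i).\tag{1}$$

The first line is host replacement and the second is reinfection. They treat $N$ hosts in uniform contact. For $\eta=1/2$ their mean-field limit has a stable polymorphic equilibrium for every $r>0$. For large enough $r$ they show that both types persist for a time at least $\exp(N^{1-o(1)})$.

At $r=0$, (1) is essentially a voter model. The underlying question is therefore whether an arbitrarily weak local force can overcome genetic drift. On lattices, the following was known.

* **In dimension $d\ge2$ it can.** For the Lotka–Volterra model of Neuhauser and Pacala [NP], see [CP, CDP] for $d\ge3$ and [CMP] for $d=2$.
* **In dimension one, strong balancing selection gives coexistence** [NP, BEM, SS1].
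* **In dimension one, weak balancing selection was predicted to fail.** Cardy and Täuber [CT] predicted an absorbing phase for the dual branching annihilating walk. Blath, Etheridge and Meredith [BEM, Conjectures 2.2 and 2.3] conjectured the same for the stepping stone model; see also [CH]. Sturm and Swart [SS1, Q4] posed the question for the Neuhauser–Pacala, affine and rebellious voter models.

Noncoexistence or interface tightness had been proved only for models with special structure [Su, ALM, NP, CD, SS2, BN]. For the three models of [SS1], the best result I know is conditional: Swart [Sw] showed that strong interface tightness would imply noncoexistence. He states as an open problem to prove noncoexistence or interface tightness, for any of these models, at any positive selection strength.

### 1.2 Results

Let $S$ be a finite set containing two *pure* states $0,1$. Any other states are called *mixed*. Fix $R\ge2$. A *rule* is a function $c:S^R\times S^R\to[0,\infty)$ that is invariant under reversing both words and satisfies $c(0^R,\cdot)=c(1^R,\cdot)=0$.

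A rule defines a Markov process $X$ on $S^{\mathbb Z}$ and on rings $S^{\mathbb Z/N\mathbb Z}$: each block of $R$ consecutive sites changes from $u$ to $v$ at rate $c(u,v)$. The rule is *type-symmetric* if it is invariant under an involution of $S$ exchanging $0$ and $1$.

Throughout, $q$ is a symmetric, irreducible, finite-range probability kernel on $\mathbb Z$ with $q(0)=0$. A *neutral rule* is given by $q$ and a function $\varphi:S\to[0,1]$ with $\varphi(0)=0$, $\varphi(1)=1$ and $0<\varphi<1$ on mixed states.

* At rate $q(j-i)$, site $i$ is replaced by $1$ with probability $\varphi(x_j)$ and by $0$ otherwise.
* Between replacements, sites independently follow a Markov chain on $S$ for which $0$ and $1$ are absorbing.

For $S=\{0,1\}$ this is the voter model.

The set of *defects* of a configuration $x$ is
$$A(x)=\{i+\tfrac12:\ (x_i,x_{i+1})\notin\{(0,0),(1,1)\}\}.$$
Call $x$ *finite* if $A(x)$ is finite. A finite $x$ is *odd* if its types at $\pm\infty$ differ, and *even* otherwise. A *kink* is a configuration with exactly one defect, such as $\cdots1100\cdots$. Let
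$$\tau=\inf\{t:|A(X_t)|\le1\}.$$
On a ring, let $T_{\rm fix}$ be the first time without defects.

**Theorem 1.** *Every neutral rule has a neighbourhood in which each rule is of one of the following two kinds.*

***Diffusive.***

* **(D1)** $\sup_xP_x(\frac12\in A(X_t))=t^{-1/2+o(1)}$.
* **(D2)** *For finite $x$, $P_x(\tau>t)\le t^{-1/2+o(1)}$ if $x$ is even, and $P_x(\tau>t)\le t^{-3/2+o(1)}$ if $x$ is odd.*
* **(D3)** *Started from a kink, the process modulo translations is positive recurrent, and its stationary number of defects has finite mean. The diffusively rescaled interface converges to a nondegenerate driftless Brownian motion.*
* **(D4)** *On a ring of $N$ sites, $\max_xE_xT_{\rm fix}$ is of order $N^2$.*

***Ballistic.*** *There are a type, say $1$, and $\beta>0$ with the following property. From any initial state, almost surely either $X$ reaches the all-$0$ state in finite time, or $X_t=1$ on $[-\beta t,\beta t]$ for all large $t$. On rings, $\max_xE_xT_{\rm fix}=O(N)$.*

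*Every type-symmetric rule in the neighbourhood is diffusive. In both cases, the only invariant laws on $\mathbb Z$ are mixtures of the all-$0$ and all-$1$ states.*

This gives noncoexistence and strong interface tightness for the Neuhauser–Pacala, affine and rebellious voter models at weak selection, which solves the problem in [Sw]. It also covers the asymmetric Neuhauser–Pacala model near the voter point.

For the host–parasite model (1) on $\mathbb Z$, with $q(1)>0$, it gives a phase transition for every $\eta$, including $\eta=1/2$.

* For small $r$, diversity is lost. On a ring of $N$ hosts this takes time $O(N^2)$. The same holds with finitely many parasites per host and any within-host selection.
* For large $r$, the mixed hosts dominate a supercritical contact process, with recovery rate $1$ and infection rate $2r\min(\eta,1-\eta)^2q(1)$. From the all-mixed state, diversity then persists for a time exponential in $N$ [DS].

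The second theorem concerns the model of [CT, BEM]. Particles on $\mathbb Z$ jump at rate $1$ with kernel $q$. Each particle gives birth to two particles at its own site at rate $s$. Each pair at a common site annihilates at rate $\kappa>0$.

**Theorem 2.** *There is $s_0=s_0(q,\kappa)>0$ such that the following holds for $s\le s_0$. From any finite even number of particles, the probability of surviving to time $t$ is at most $t^{-1/2+o(1)}$. Consequently the stepping stone model with balancing selection,*
$$du_i=\sum_jq(j-i)(u_j-u_i)\,dt+2s\,u_i(1-u_i)(1-2u_i)\,dt+\sqrt{\kappa u_i(1-u_i)}\,dW_i,$$
*satisfies $E[u_i(t)(1-u_j(t))]\le t^{-1/2+o(1)}$ for all fixed $i,j$, uniformly in the initial state.*

The neighbourhoods obtained are not explicit. I do not prove that these models have a single critical value.

### 1.3 Method and external facts

Three Brownian motions avoid each other for time $t$ with probability of order $t^{-3/2}$. An interface makes about $L^2$ attempts to split in time $L^2$, and each should reach size $L$ with probability about $L^{-3}$. Splitting should therefore be invisible at large scales. This heuristic is known [CT, SV].

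The difficulty is that the exponent $3/2$ is needed for the perturbed process, and from arbitrarily dense states. We obtain it by induction on scales. Four estimates at scales below $L$ imply that, at scale $L$, defects follow independent Brownian motions and the survivors keep their order. This reproduces three of the estimates at scale $L$. The fourth bounds the drift, and its failure gives the ballistic case.

Besides textbook results, we use the following facts.

* **(E1)** The voter model with kernel $q$, started from a kink, is positive recurrent modulo translations [CD].
* **(E2)** Its leftmost and rightmost defects converge in path space to a Brownian motion under diffusive scaling [NRS, BMSV].
* **(E3)** Two independent Brownian motions started in an interval of length $w$ keep their order up to time $t$ with probability at most $Cw/\sqrt t$. For three, the bound is $C(w/\sqrt t)^3$ [G].
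* **(E4)** With $y=1-2u$ and $n_t(i)$ the particle numbers in Theorem 2, $E\prod_iy_i(t)^{n_0(i)}=E\prod_iy_i(0)^{n_t(i)}$ [BEM, Lemma 2.1].

## 2. Good scales

Fix a neutral rule $c_0$. We consider only rules in a bounded neighbourhood of $c_0$ with $c\ge c_0/2$. Two facts follow from the definition of a rule.

**(S1)** Finite configurations stay finite and keep their parity. A jump creates defects only within distance $R$ of an existing defect.

**(S2)** Suppose the defects are divided into consecutive groups at mutual distances greater than $3R$. Extending the pure stretches on both sides of a group to infinity gives a finite configuration, called a *piece*. Parities of pieces add. The pieces evolve as independent copies of the process until two come within distance $3R$.

We follow four quantities. Suprema over $x$ are over finite configurations unless stated otherwise.

*Fronts.* Let $D(t)$ be the greatest distance by which $\min A(X_\cdot)$ has moved to the left of its initial position by time $t$. By reflection, bounds on $D$ also apply to the right front.

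*Sparsity.* An interval is *$(m,L)$-sparse* if its defects can be covered by $m$ intervals of radius $L^{0.9}$. Put
$$f(L;W,m)=\sup P_x\big(I\text{ is not }(m,L)\text{-sparse at time }L^2\big).$$
The supremum is over intervals $I$ of length $WL$, over finite $x$, and also over all configurations on rings of at least $10WL$ sites.

*Collapse.* Let $F(r)$ be the event that $\tau>r^2$, or that a defect lies outside $[-r,r]$ at some time $t\le\tau$. Put $\theta(x)=5/2$ for odd $x$ and $\theta(x)=1/2$ for even $x$.

*Cycles.* Start from a kink with $1$'s on the left. Let $\Theta$ be the first time, from the first jump onwards, at which $X$ is a kink. Let $\Delta$ be the displacement of the kink at that time. Let $\Lambda$ be the maximum of $\sqrt\Theta$ and the greatest distance of a defect from the starting point during $[0,\Theta]$. Put
$$v(L)=L\,E[\Delta;\ \Lambda\le L^{0.9}].$$
For a type-symmetric rule, reflection combined with exchange of types gives $v\equiv0$. The same holds for $c_0$, which evolves from a kink as a voter model.

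A *scale* is a power of two. Set $p=10^{-9}$. We shall choose, in this order, a large integer $a$, a large power of two $M$, a small $\gamma>0$, and a large scale $L_0\ge10R$. Put
$$B=M^{1/4},\qquad K=M^{10}.$$

**Definition.** A scale $L$ is *good* for $c$ if:

* **(G1)** $\sup_xP_x(D(L^2)>BL)\le1/2$;
* **(G2)** $f(L;M,aM)\le p$;
* **(G3)** $P_x(F(KL/2))\le K^{-\theta(x)}$ whenever $A(x)\subset[-L,L]$;
* **(G4)** $|v(L)|\le\gamma$.

**Lemma 1.** *Suppose $L$ is a scale and all scales in $[L_0,L]$ are good. Then, with $C$ independent of $c$ and $L$,*
$$\sup_xP_x(D(r^2)>yBr)\le2^{1-y/4}\qquad(L_0\le r\le L,\ y>0),\tag{2}$$
$$P_x(F(r))\le C(w/r)^{\theta(x)}\qquad(A(x)\subset[-w,w],\ L_0\le w\le r\le L),\tag{3}$$
$$P(\Lambda>r)\le Cr^{-5/2}\qquad(1\le r\le L).\tag{4}$$

*Proof.* For (2), take the scale $\ell\in[r,2r)$. Restart whenever the front has advanced by more than $B\ell$. Each such stage covers at most $B\ell+R\le4Br$. Given the past, it is completed within time $\ell^2$ with probability at most $1/2$. At least $\lfloor y/4\rfloor$ stages must be completed. This argument uses only (G1) at scale $\ell$.

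For (3), take the scale $\ell\in[w,2w)$. If $F(K\ell/2)$ occurs, it is detected by time $(K\ell/2)^2$, and at that moment all defects lie in $[-K\ell,K\ell]$. Restart at scale $K\ell$, and continue. Since $\sum_{j\le k}(K^j\ell/2)^2\le(K^k\ell)^2$, the event $F(K^k\ell)$ requires $k$ successive failures. Its probability is at most $K^{-k\theta(x)}$. Take the largest $k$ with $K^k\ell\le r$. If there is none, the bound is trivial.

For (4), apply (3) after the first jump from the kink. The holding time is exponential, with rate bounded below. ∎

### Starting the induction

Write $\operatorname{LS}$ for $\limsup_{L\to\infty}\limsup_{c\to c_0}$, where $L$ runs through scales and $c=c_0$ is allowed. Section 6 proves that there are constants $B_0,C_0$ such that, for $W,m,t\ge1$:

* **(B1)** $\operatorname{LS}\sup_xP_x(D(L^2)>B_0L)\le1/4$;
* **(B2)** $\operatorname{LS}f(L;W,m)\le C_0W/m$;
* **(B3)** $\operatorname{LS}\sup_{A(x)\subset[-L,L]}P_x(\tau>tL^2)$ is at most $C_0t^{-1.4}$ over odd $x$ and at most $C_0t^{-0.4}$ over even $x$.

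**Lemma 2.** *If $a\ge2C_0/p$ and $M$ is large enough, there is $L_0$ such that each scale $L\ge L_0$ is good for all rules in some neighbourhood of $c_0$. The neighbourhood may depend on $L$ and $\gamma$.*

*Proof.* (G1) and (G2) follow from (B1) and (B2). (G4) follows from continuity of $v(L)$ in $c$.

For (G3), put $t=K^2/M=M^{19}$. The event $F(KL/2)$ requires either $\tau>tL^2$ or an advance of a front by $(K/2-1)L$ in time $tL^2$. By (B3), the first probability is at most $2C_0M^{-26.6}$ in the odd case and $2C_0M^{-7.6}$ in the even case. By the proof of (2), the second is at most $4\cdot2^{-M^{1/4}/12}$. The required bounds are $M^{-25}$ and $M^{-5}$. ∎

In particular (4) holds for $c_0$ and all $r$. Hence $\sigma_0^2=E_{c_0}\Delta^2/E_{c_0}\Theta$ is finite and positive. It depends only on $c_0$, so we may use it when making the final choice of $a$ and $M$.

## 3. Tracking defects by independent Brownian motions

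Call a sequence $(c_n,L_n)$ *regular* if:

* the $L_n$ are scales tending to infinity;
* all scales in $[L_0,L_n)$ are good for $c_n$;
* either $c_n\to c_0$ or $c_n$ is constant.

We drop the index $n$. "With high probability" (whp) refers to $n\to\infty$.

By (4),
$$|v(L)-2v(L/2)|\le L\cdot L^{0.9}\,P(\Lambda>(L/2)^{0.9})\le CL^{-0.35}.\tag{5}$$
So along a subsequence $v(L)\to v_\infty$, with $|v_\infty|\le2\gamma$. With expectations taken under the limit rule, put
$$\sigma^2=E\Delta^2/E\Theta,\qquad\mu=v_\infty/E\Theta.$$
These are finite by (4). Also $\sigma>0$, because a single replacement can shift a kink.

**Lemma 3 (one piece).** *Along such a subsequence, start with all defects within $o(L)$ of $yL$, and fix $T$.*

1. *Whp $\tau=o(L^2)$, and until time $\tau$ all defects stay within $o(L)$ of $yL$.*
2. *If the configuration is odd, then whp every cycle begun between times $\tau$ and $TL^2$ has $\Lambda\le L^{0.9}$. The path $\xi(t)=L^{-1}\min A(X_{tL^2})$ converges on $[0,T]$ to a Brownian motion from $y$ with variance $\sigma^2$. Its drift is $\mu$ if the $1$'s are on the left, and $-\mu$ otherwise.*

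*Proof.* Choose $w=o(L)$, with $w\ge L_0$, that bounds the initial distances. Then (3) with $r=\sqrt{wL}$ gives part 1.

After $\tau$ the cycles are i.i.d. The holding rate of a kink is bounded, so whp only $O(L^2)$ cycles begin before time $TL^2$. By (4), the probability that one of these has $\Lambda>L^{0.9}$ is $O(L^2L^{-2.25})=o(1)$.

We may therefore replace the cycles by i.i.d. cycles conditioned on $\Lambda\le L^{0.9}$. For these, $E\Lambda^{9/4}$ is bounded, so $\Delta^2$ and $\Theta$ are uniformly integrable. Their laws converge to the cycle law of the limit rule, and $L\,E\Delta\to v_\infty$. Part 2 follows from the law of large numbers and Donsker's theorem for triangular arrays. The other orientation follows by reflection. ∎

Now fix a bounded interval $J$, a number $m$ and a time $T$. Start from configurations in which $LJ$ is $(m,L)$-sparse. They may be finite configurations on $\mathbb Z$, or configurations on rings of at least $2|J|L$ sites.

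Along a subsequence, the centres of the covering intervals, divided by $L$, converge. Let $y_1<\dots<y_k$, with $k\le m$, be the distinct limits in the interior of $J$. The defects associated with $y_j$ form the $j$-th *inner piece*. We may assume that its two end types do not depend on $n$.

The remaining defects form a left and a right *outer piece*, possibly empty. On a ring they form a single outer piece with two fronts, which we unroll and regard as a configuration on $\mathbb Z$.

Construct $X$ as follows.

* Run independent copies of the process from all the pieces. Let $Z^j$ be the copy started from the $j$-th inner piece.
* When two current pieces come within distance $3R$, merge them and evolve the union with fresh randomness. A union involving an outer piece is outer.
* Discard pieces that have no defects left.
* On a ring, also merge into the outer piece any inner piece that leaves $LJ$.
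* If the two outer fronts come within distance $3R$, no inner piece remains, and we simply continue $X$.

By (S2), this process has the correct law. Each $Z^j$ keeps running after its piece has merged, although it is then no longer part of $X$. For odd $Z^j$, let $\xi^j$ be its rescaled path as in Lemma 3, and call the piece *free* until it merges.

In the next lemma time is measured in units of $L^2$.

**Lemma 4 (tracking).**

* **(a)** *The $\xi^j$ converge jointly to independent Brownian motions as in Lemma 3. Those that are free at time $t$ have kept their order throughout $[0,t]$.*
* **(b)** *Whp, at all times $t\le T$, each inner piece lies within $o(L)$ of some $L\xi^j(t)$, or else $t=o(1)$ and it lies within $o(L)$ of some $Ly_j$.*
* **(c)** *For each fixed $t\in(0,T]$, whp every inner piece at time $t$ is free and lies in an interval of radius $L^{0.9}$.*
* **(d)** *If $m\ge4T$ and $0<z<|J|/2$, the probability that an outer front gets a distance $zL$ into $LJ$ by time $T$ is at most*
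$$8\exp\Big(-\frac{z}{40B\sqrt{mT}}\Big)+o(1).$$

*Proof.* Part (a) follows from Lemma 3 and (S1), since pieces cannot pass each other without merging.

Call a merger of two inner pieces *irregular* if at least one of them is even. Before the first irregular merger, every inner piece is an original even piece, a free piece, or the union of two formerly free pieces. Such a union is even, and whp it has width $o(L)$ when formed. There are at most $m$ unions. So by Lemma 3, whp the copy started from each even piece vanishes within time $o(1)$, and within distance $o(L)$ of where it began.

Consider the first irregular merger. Suppose it involves an original even piece. Then it occurs at time $o(1)$, when all inner pieces are still near their distinct starting points, which is impossible. Otherwise it involves a union formed a time $o(1)$ earlier, together with a free piece or another such union. Three of the paths $\xi^j$ are then within $o(1)$ of each other. This has vanishing probability, since three independent Brownian motions from distinct points never coincide.

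So whp there is no irregular merger, and (b) follows. At a fixed time $t>0$, whp no two paths $\xi^j$ are within $o(1)$. Hence no even inner piece is present, and (c) follows from Lemma 3.

For (d), divide time at the multiples of $T/m$ and at the times when an inner piece joins an outer piece. This gives at most $2m$ phases. By (b), whp the mergers contribute $o(L)$ in total to the penetration into $LJ$.

During a phase, an outer piece is a copy of the process. Put $r=L\sqrt{T/m}\le L/2$. The advance $D_i$ of a given front in phase $i$ then satisfies (2), conditionally on the past. Hence $E\exp(D_i/(10Br))\le4$. By convexity,
$$E\exp\Big(\frac{\sum_iD_i}{20mBr}\Big)\le4.$$
Since $mr=L\sqrt{mT}$, Markov's inequality gives
$$P\Big(\sum_iD_i>zL/2\Big)\le4\exp\Big(-\frac z{40B\sqrt{mT}}\Big).$$
Add the bounds for the two fronts. ∎

Every sequence of starting configurations has a subsequence to which Lemma 4 applies. The asymptotic bounds that we deduce from it are therefore uniform in the starting configuration, and can be used at stopping times.

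## 4. The induction

Survivors keep their order. The next lemma shows that this alone thins out a dense family.

**Lemma 5.** *For $\varepsilon>0$ there is $C_\varepsilon=C_\varepsilon(\sigma)$ with the following property. Take at most $m$ independent Brownian motions with variance $\sigma^2$ and drifts $\pm\mu$, started at distinct points of an interval of length $W\ge1$. For $t\in[\frac12,1]$, the largest subfamily having the same order at times $0$ and $t$ has expected size at most $\varepsilon m+C_\varepsilon W$.*

*Proof.* The longest increasing subsequence of a uniform permutation of $g$ elements has mean $O(\sqrt g)$. Choose $g$ so that this mean is at most $\varepsilon g/2$.

Choose $\delta$ so small that, for $g$ motions with equal drift started within distance $\delta$, the positions at time $t$ are within $\varepsilon/2$ of an i.i.d. sample in total variation. Such a group contributes at most $\varepsilon g$ in expectation.

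Cut the interval into cells of length $\delta$, and form as many such groups as possible in each cell. At most $2g\lceil W/\delta\rceil$ motions are left over. ∎

**Lemma 6.** *Let $\lambda\ge2$ be a power of two, let $W'\ge W\ge1$, and suppose $\nu=3\lambda W'/W$ is an integer. Along any regular sequence,*
$$\limsup f(L;W',m')\le\big(\nu\limsup f(L/\lambda;W,m)\big)^{\lambda^2/2}+8\exp\Big(-\frac{W'}{40B\sqrt{\nu m}}\Big)+\rho.$$
*Here one may take $\rho=(\varepsilon\nu m+3C_\varepsilon W')/m'$, or $\rho=0$ if $m'\ge\nu m$.*

*Proof.* Put $\ell=L/\lambda$. Enlarge the target interval concentrically to length $3W'L$. It then consists of $\nu$ intervals of length $W\ell$.

Inspect it at the times $\ell^2,2\ell^2,\dots,L^2/2$. At each inspection, given the past, it fails to be $(\nu m,L)$-sparse with probability at most $\nu f(\ell;W,m)$. The first term bounds the probability that all inspections fail.

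At the first success apply Lemma 4 with $T=1$. The remaining time lies in $[\frac12,1]$ and takes finitely many values. By (d), the second term bounds the probability that an outer piece reaches the target interval. Otherwise, by (c), whp its defects at time $L^2$ are covered by one interval of radius $L^{0.9}$ for each free piece.

There are at most $\nu m$ free pieces. By (a), Lemma 5 and Markov's inequality, there are more than $m'$ with probability at most $\rho+o(1)$. ∎

**Proposition 7.** *The constants can be chosen so that, along every regular sequence with $c_n\to c_0$, conditions (G1)–(G3) hold at scale $L_n$ for all large $n$.*

*Proof.* Here $\sigma=\sigma_0$. Put $\varepsilon=p/24$ and fix an integer $a\ge\max(2C_0,12C_\varepsilon)/p$. We take $M$ large enough for Lemma 2 and for the estimates below. In this proof, the constants $C$ do not depend on $M$.

Given $M$, choose $\gamma$ so small that $|\mu|\le1$, and that drifts $\pm\mu$ change the joint law of $aM$ Brownian motions on $[0,K^2]$ by at most $K^{-3}$ in total variation. Finally take $L_0$ from Lemma 2.

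*Proof of (G2).* Apply Lemma 6 with $\lambda=2$, $W=W'=M$ and $m=m'=aM$. It gives
$$\limsup f(L;M,aM)\le(6p)^2+8\exp\Big(-\frac{M^{1/4}}{40\sqrt{6a}}\Big)+\frac p2.$$
This is less than $p$ once
$$8\exp\Big(-\frac{M^{1/4}}{40\sqrt{6a}}\Big)\le\frac p4.\tag{6}$$

*Proof of (G1).* Translate so that the leftmost defect is next to the origin. Run for time $\ell^2$, where $\ell=L/64$. By (2), the front advances by more than $BL/2$ with probability at most $2^{-7}$. By (G2) at scale $\ell$, the interval $[-ML,ML]$ is then $(m,L)$-sparse with $m=128aM$, except with probability $128p$.

Apply Lemma 4 with $J=[-M,M]$ and $T=1$. There is no left outer piece. The right outer piece reaches the origin with probability at most
$$8\exp\big(-M/(80B\sqrt m)\big)+o(1).$$
The limiting Brownian motions start in $[-B/2,\infty)$. One of them reaches $-0.9B$ with probability at most
$$m\exp\big(-(0.4B-1)^2/(2\sigma_0^2)\big).$$
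Both exponential terms tend to $0$ as $M\to\infty$. By Lemma 4(b), the total failure probability is at most $1/4+o(1)$ for large $M$.

*Proof of (G3).* Let $A(x)\subset[-L,L]$ and put $\ell=4L/M$. Inspect $[-2L,2L]$, which has length $M\ell$, at the times $\ell^2,\dots,M\ell^2$. It is $(aM,L)$-sparse at one of these times, except with probability $p^M$. By (2), no defect leaves it by time $M\ell^2$, except with probability $4\cdot2^{-M^{1/4}/16}$.

At the first success apply Lemma 4 with $J=[-3,3]$, so that there are no outer pieces. Put $t=K^2/M=M^{19}$ and $T=t+1$. At a cost of $K^{-3}$, take the Brownian motions to be driftless. One of them leaves $[-K/3,K/3]$ by time $T$ with probability at most $CMe^{-M/C}$.

Suppose $x$ is odd. By (E3), the probability that some three of the motions keep their order up to time $t$ is at most
$$C(aM)^3t^{-3/2}\le CM^{-25.5}.$$
Otherwise, by Lemma 4 and parity, whp exactly one piece is left at time $tL^2$, and it is free. By Lemma 3, whp it becomes a kink within a further time $L^{1.8}$.

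Suppose $x$ is even. The probability that some two of the motions keep their order is at most
$$C(aM)^2t^{-1/2}\le CM^{-7.5}.$$
Otherwise, by parity, whp no piece is left.

The total time used is at most $(t+2)L^2\le(KL/2)^2$. For large $M$, the total failure probabilities are less than $K^{-5/2}=M^{-25}$ and $K^{-1/2}=M^{-5}$ respectively. ∎

Let $L^*(c)\le\infty$ be the first scale $\ge L_0$ that is not good for $c$. By Lemma 2, $L^*(c)\to\infty$ as $c\to c_0$. Applying Proposition 7 to sequences $(c_n,L^*(c_n))$ gives the following.

**Corollary 8.** *For all $c$ in a neighbourhood of $c_0$, either every scale $\ge L_0$ is good, or $|v(L^*(c))|>\gamma$. For type-symmetric $c$ in this neighbourhood, every scale $\ge L_0$ is good.*

In the type-symmetric case, (3) already shows that finite even configurations die out and that interfaces are tight. The next section derives the full theorem.

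## 5. Proof of Theorem 1

### 5.1 Sparsity with high probability

**Lemma 9.** *For every $h\ge2$ there are $W,m$ with*
$$m\ge4h,\qquad hB\sqrt m\le W\le\exp(C\log^2h),$$
*such that $\limsup f(L;W,m)\le e^{-h}$ along every regular sequence in which $L$ itself is good.*

*Proof.* Define
$$\lambda_k=2^{k+4},\qquad W_0=M,\quad W_{k+1}=\lambda_k^2W_k,\qquad m_0=aM,\quad m_{k+1}=3\lambda_k^3m_k.$$
Then $u_k=W_k/(B\sqrt{m_k})$ satisfies $u_{k+1}\ge2u_k$. By (6), $e^{-u_0/40}\le p/4$.

Let $\varepsilon_k$ be the supremum of $\limsup f(L;W_k,m_k)$ over the sequences in question. This class is preserved by replacing $L$ with $L/\lambda_k$. We have $\varepsilon_0\le p$, and Lemma 6 gives
$$\varepsilon_{k+1}\le(3\lambda_k^3\varepsilon_k)^{\lambda_k^2/2}+8(p/4)^{2^{k+1}}.$$
Since $3\lambda_k^3\le p^{-2^{k-1}}$, induction yields $\varepsilon_k\le p^{2^k}$. Take $k=\lceil\log_2h\rceil$. ∎

### 5.2 If all scales are good, the rule is diffusive

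Fix such a rule. Then (2)–(4) hold with no upper limit on $r$, and the constant sequence is regular. Since $v(L)$ is bounded, $E\Delta=0$. By (5), $\mu=0$.

Let $H$ be a large power of two, and put $h=\log^2H$. Take $W,m$ from Lemma 9. Then $W,m=H^{o(1)}$ as $H\to\infty$.

**Proof of (D2).** Start with $A(x)\subset[-L,L]$. By (2) and Lemma 9, except with probability $Ce^{-h/C}+o(1)$, all defects stay in $[-WL/2,WL/2]$ until time $L^2$, and this interval is then $(m,L)$-sparse.

Repeat the last part of the proof of (G3), with $J=[-W,W]$ and $t=H^2/h$. For odd $x$ this gives
$$\limsup_{L\to\infty}\sup_xP_x(F(HL/2))\le Cme^{-h/C}+Cm^3W^3t^{-3/2}=H^{-3+o(1)}.$$
For even $x$ the bound is $Cme^{-h/C}+Cm^2Wt^{-1/2}=H^{-1+o(1)}$.

Thus, for any $\delta>0$ and a suitable $H$, condition (G3) holds at all large scales with $H$ in place of $K$ and with exponents $3-\delta$ and $1-\delta$. The iteration that proved (3) now gives (D2).

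**Proof of (D1).** Let
$$\Phi(r)=\sup\big\{P_x(\tfrac12\in A(X_t)):\ x\text{ finite},\ \ t\ge r^2\text{ or }A(x)\cap[-r,r]=\emptyset\big\}.$$
Put $\ell=L/H$ and $r=hBL$, and take $(x,t)$ as in the definition of $\Phi(r)$. Let $Q=[-2\ell,2\ell]\times[(t-\ell^2)^+,t]$.

When a defect first appears in $Q$, either the remaining time is $\ell^2$ or there is no defect in $[-\ell,\ell]$. By the strong Markov property,
$$P_x(\tfrac12\in A(X_t))\le P_x(\text{a defect visits }Q)\,\Phi(\ell).$$

If $t<2L^2$, then $[-r,r]$ initially has no defects. One of the two facing fronts must advance by $r/2$. By (2), this has probability at most $4\cdot2^{-h/16}$.

If $t\ge2L^2$, then $[-WL/2,WL/2]$ is $(m,L)$-sparse at time $t-L^2$, except with probability $e^{-h}+o(1)$. Apply Lemma 4 from that time. An outer piece reaches $Q$ with probability at most $8e^{-h/160}+o(1)$. Each limiting Brownian motion visits $[-3/H,3/H]$ during $[1-H^{-2},1]$ with probability at most $C/H$.

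Therefore $\Phi(hBL)\le H^{-1+o(1)}\Phi(L/H)$ for all sufficiently large scales $L$. The ratio of the two arguments is $H^{1+o(1)}$. Iterating, and then letting $H\to\infty$, gives $\Phi(r)\le r^{-1+o(1)}$. This is the upper bound for finite $x$. It extends to all $x$ by the Feller property.

For the lower bound, start from a kink at the origin. By (2), with probability at least $1/2$ there is a defect within $C\sqrt t$ of the origin at time $t$. Some position is therefore a defect with probability at least $1/(C'\sqrt t)$. Translate the kink accordingly.

**Proof of (D3).** By (4), $E\Lambda^2<\infty$. This gives $E\Theta<\infty$, hence positive recurrence. Together with $E\Delta=0$ it gives the invariance principle.

For the mean number of defects, apply (D1) from time $t/2$ to positions within $t^{0.6}$ of the origin, and apply (2) to the other positions. For $t\ge1$,
$$E\big[|A(X_t)|;\ \Theta>t\big]\le Ct^{0.6}\,P(\Theta>t/2)\,t^{-0.45}+Ct^{-2}\le Ct^{-1.1}.$$
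Hence $E\int_0^\Theta|A(X_t)|\,dt<\infty$.

**Proof of (D4).** Choose the scale $L$ with $10ML\le N<20ML$. By (G2), with probability at least $1-20p$ the whole ring is $(m',L)$-sparse at time $L^2$, where $m'=20aM$. It then has a pure arc of length at least $N/(2m')$.

Cut the ring in the middle of this arc. We get an even configuration on $\mathbb Z$, with defects in $(0,N)$ at distance of order $N$ from the endpoints. The two processes agree as long as the defects stay away from the endpoints.

Pass to a subsequence on which $N/L$ converges, and apply Lemma 4 with no outer pieces. With positive probability, the Brownian motions stay inside $(0,\lim N/L)$ and are in reversed order at time $1$. Then at most one piece is left, and by parity none.

So for large $N$, fixation occurs by time $2L^2$ with probability bounded below, uniformly in the initial state. The Markov property gives $\max_xE_xT_{\rm fix}\le CN^2$.

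For the lower bound, start from two opposite kinks on the ring. Fixation requires some front to advance by $N/5$. By (2), with probability at least $1/2$ this takes time at least $N^2/C$.

### 5.3 Otherwise the rule is ballistic

It suffices to show the following: if $c_n\to c_0$ and $L^*(c_n)<\infty$ for all $n$, then infinitely many $c_n$ are ballistic.

Put $L=L^*(c_n)/2$. This gives a regular sequence in which $L$ is good. By Corollary 8 and (5), $|v(L)|\ge\gamma/2-o(1)$. So $\mu\ne0$ along a subsequence. Renaming the types if necessary, assume $\mu>0$.

Let $x$ be finite and nonconstant, with $1$'s at $-\infty$. Put $Y_t=\min A(X_t)$, with $\min\emptyset=+\infty$, and translate so that $Y_0=\frac12$. Take a large integer $h$, and take $W,m$ from Lemma 9. Set
$$t_0=(h+1)L^2,\qquad G=\min(Y_{t_0}-Y_0,\ L).$$

Except with probability $2^{1-\sqrt h/4}+e^{-h}+o(1)$, at time $L^2$ the front has advanced by at most $\sqrt hBL$ and $[-WL/2,WL/2]$ is $(m,L)$-sparse. Apply Lemma 4 from that time, with $T=h$. There is no left outer piece. The right one stays to the right of $WL/4$, except with probability $8e^{-\sqrt h/160}+o(1)$.

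If the leftmost piece at time $t_0$ is inner, then whp it is free. It has $1$'s on its left, so its Brownian motion has drift $+\mu$. For large $h$, the probability that some motion with this drift ends below $2$ is at most $me^{-h/C}$. Thus
$$\limsup_n\sup_xP_x(G<L)\le Ce^{-\sqrt h/C}.$$

Next, $G\ge-D(t_0)$. Also $D(t_0)$ is at most a sum of $h+1$ variables, each of which satisfies (2) with $r=L$ conditionally on the past. So $D(t_0)$ has an exponential tail, uniformly in $x$, and $ED(t_0)^2\le C(hL)^2$. By Cauchy–Schwarz,
$$E_xG\ge L-ChL\,P_x(G<L)^{1/2}\ge L/2$$
for all such $x$, if first $h$ and then $n$ are large.

Fix such a rule. For small $\vartheta>0$ we have $E_xe^{-\vartheta G}\le e^{-\vartheta L/4}$, uniformly in $x$. Apply this at the times $kt_0$, and use the tail of $D(t_0)$ between them. A union bound gives $\beta,y_0>0$ such that
$$P_x(Y_t\ge Y_0-y_0+2\beta t\ \text{ for all }t)\ge0.9.\tag{7}$$
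The reflected statement also holds.

By (S2) and (7), an interval of $1$'s of length $2y_0+4R$ expands forever, at speed at least $2\beta$ in both directions, with probability at least $0.8$. This holds whatever the finite configuration outside it. It extends to infinite configurations by approximation on bounded time intervals.

If $x$ is not identically $0$, replacement moves create such an interval within unit time with probability bounded below. This uses irreducibility of $q$, the positivity of $\varphi$ off $0$, and $c\ge c_0/2$. By Lévy's zero–one law, type $1$ takes over almost surely on the event that $X$ never becomes identically $0$.

On a ring, create such an interval and cut the ring in its middle. With probability at least $0.8$, both fronts of the resulting configuration obey (7). They then never come near the cut, and all defects vanish within time $O(N)$. Hence $\max_xE_xT_{\rm fix}=O(N)$.

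Finally, in both the diffusive and the ballistic case, $P_x(i+\frac12\in A(X_t))\to0$ for every $x$ and $i$. So every invariant law is concentrated on the two configurations without defects. This proves Theorem 1, subject to (B1)–(B3).

## 6. The starting estimates for neutral rules

For fixed $L$, the probabilities in (B1)–(B3) are continuous in $c$, uniformly in the initial state and the ring size. This follows from the usual graphical coupling for bounded finite-range rates. So it suffices to treat $c_0$.

Following replacements backwards gives each site an ancestral line. These lines are coalescing random walks with kernel $q$. All descendants of a pure site have its type.

**(B1).** Suppose $x$ is pure and constant on $(-\infty,0]$. Then there are no defects to the left of the leftmost descendant of $[1,\infty)$, apart from the adjacent bond. Apply (E2).

**(B2).** Two adjacent sites have the same pure type at time $t$ if their ancestral lines merge within time $t/2$ and the merged line then jumps at least once. So each position is a defect with probability at most $Ct^{-1/2}+e^{-t/2}$. This also holds on rings, where two walks meet no later than their lifts to $\mathbb Z$. Apply Markov's inequality to the number of defects.

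**(B3).** Whp, by time $\log^2L$ all mixed sites have been replaced and the fronts have moved by $o(L)$. So we may assume that $X$ is a voter model, constant on each side of $I=[-2L,2L]$.

Let $N_i(t)$ be the number of descendants of site $i$, and let $\Xi_t=\{i:N_i(t)>0\}$. We claim that for $i\ne j$,
$$P(i\in\Xi_t)\le Ct^{-1/2},\qquad P(i,j\in\Xi_t)\le C|i-j|\,t^{-3/2}.\tag{8}$$

While positive, $N_i$ jumps by $+1$ and by $-1$ at equal rates, each at least $1$. Let $g(t,k)$ be the probability that a walk from $k$, jumping at rate $1$ in each direction, avoids $0$ until time $t$. It is increasing in $k$. It is also concave in $k$, because its second difference equals $\partial_tg\le0$.

Hence $g(t-s,N_i(s))$ is a supermartingale in $s$. So is the product $g(t-s,N_i(s))\,g(t-s,N_j(s))$, because common jumps of $N_i$ and $N_j$ have opposite signs. Since $g(t,1)\le Ct^{-1/2}$, we get the first bound in (8), and also $P(i,j\in\Xi_t)\le C/t$.

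Apply this last bound to each pair of descendants at time $t$:
$$P(i,j\in\Xi_{2t})\le\frac Ct\,E[N_i(t)N_j(t)].$$
The transition kernel of two walks killed on meeting is symmetric. So the expectation equals the probability that walks from $i$ and $j$ do not meet by time $t$, which is at most $C|i-j|t^{-1/2}$. This proves (8).

Put $u=tL^2/3$. In the even case, $X_u$ is constant unless $\Xi_u$ meets $I$. By (8), this has probability at most $Ct^{-1/2}$.

In the odd case, $|\Xi_u\cap I|\le1$ except with probability $Ct^{-3/2}$. Then from time $u$ onwards, $X$ agrees with one of the two voter models obtained by initially filling $I$ with $0$'s or with $1$'s. Both start from kinks. By (E1), whp each is a kink at some time in $[u,2u]$. This proves (B3) and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Very large piles of particles spread arbitrarily far in bounded time, as they do for spatial coalescents [ABL]. We allow for this by giving each pile a width. For a finite particle configuration $x=(n(i))$, define
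$$A(x)=\bigcup_i\{j\in\mathbb Z:|j-i|<n(i)\}.$$
The parity of $x$ is that of its number of particles. A kink is now a single particle.

With $R$ equal to the range of $q$ plus $2$, facts (S1) and (S2) hold. The cycle law is continuous at $s=0$, and $v\equiv0$ by reflection.

Sections 2–4, Lemma 9 and the proof of (D2) use nothing else about the process, apart from translation and reflection invariance and (B1)–(B3). They therefore apply here, with $s\in[0,1]$ in place of $c$, with $s=0$ in place of $c_0$, and with rings omitted. It remains to verify (B1)–(B3).

**Moments.** The generator applied to $n(i)^2$ is at most
$$C\Big(1+n(i)^2+\sum_jq(j-i)n(j)^2\Big)-\kappa\,n(i)^3.$$
By Jensen's inequality, $V(t)=\max_iEn_t(i)^2$ satisfies $V'\le C(1+V)-\kappa V^{3/2}$. Hence, uniformly in the initial state and in $s$,
$$En_t(i)^2\le C\qquad(t\ge1).\tag{9}$$

Call the particles present at time $1$ *old*. By (9), later births occur at mean rate at most $Cs$ per site. So the probability that a particle born after time $1$ visits a given bounded space-time box tends to $0$ as $s\to0$, uniformly in the initial state.

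Give the old particles independent walks, continued after death. Give each pair a clock that rings at rate $\kappa$ while the two walks coincide. Once the clock of a pair has rung, at most one of the two is alive.

**Density.** We claim that, uniformly in the initial state and in $s$:
$$\text{at time }t\ge1,\text{ any interval of length }\sqrt t\text{ contains at most }C\text{ old particles on average.}\tag{10}$$

Let $\psi(y)=(1+y^2)^{-1}$. Put $U(t)=\sup_wE\sum_z\psi((z-w)/\sqrt t)$, where $z$ runs over the positions of the old particles alive at time $t$.

At time $t$, cut the line into cells of length $\delta\sqrt t$, and form as many groups of $g$ old particles as possible in each cell. Two walks from one cell meet within time $t/2$ with probability $1-O(\delta)$. By recurrence, their clock then rings within an almost surely finite time. So for small $\delta=\delta(g)$ and large $t$, all clocks within a group ring during $[t,2t]$ with probability at least $1-1/g$. The group then has at most $2$ survivors on average.

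We have $\psi(y+y')\le2\psi(y)(1+y'^2)$, and the rescaled displacements have bounded fourth moments. By Cauchy–Schwarz, the expected contribution of a group at time $2t$ is at most $Cg^{-1/2}$ times its contribution at time $t$. Ungrouped particles contribute at most $Cg/\delta$. Thus
$$U(2t)\le Cg^{-1/2}U(t)+Cg/\delta,$$
with $C$ independent of $g$. Choose $g$ large, and use (9) for bounded $t$. Then $U$ is bounded, which proves (10).

**(B2).** Enlarge the target interval concentrically to length $3WL$. By (10), it contains at most $m$ particles at time $L^2$, except with probability $CW/m+o(1)$. Their defects are covered by $m$ intervals of radius $m$. By (9), a pile outside the enlarged interval contributes a defect to the target with probability at most $C\sum_{d\ge L}d^{-2}=o(1)$.

**(B1).** Let $\min A(x)=0$. Then $n_0(i)=0$ for $i<0$, and $n_0(i)\le i+1$ for $i\ge0$. A first-moment bound that ignores annihilation shows that whp no particle passes $-L$ by time $1$.

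For $b\ge1$ and $0\le k<\log_2L$, put $t_k=4^{-k}L^2$ and $d_k=b2^{-k/2}L$. Fix a point $z$. Consider the event that an old particle in $[z,\infty)$ at time $t_{k+1}$ passes $z-d_k$ by time $t_k$. By (10) and Doob's inequality, its probability is at most
$$C\sum_{j\ge0}\frac{t_k}{(d_k+j\sqrt{t_{k+1}})^2}\le\frac{C2^{-k/2}}b.$$
Since $\sum_kd_k\le4bL$, no particle passes $-5bL$ by time $L^2$, except with probability $C/b+o(1)$.

It remains to control the piles. We claim that whp $n_t(i)\le|i|+L$ for all $i$ and all $t\le L^2$. Stop the process at the first violation. Fix $i$, and put $w=|i|+L$ and $\zeta=w^{1/4}$.

Before stopping, $n(i)$ increases at rate at most $Cw$, by at most $2$ at a time. When $n(i)\ge w/4$, annihilation at $i$ has rate at least $w^2/C$. So for large $L$, the generator applied to $\zeta^{n(i)}$ is nonpositive in that range. Otherwise it is at most $Cw\zeta^{w/4+2}$.

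The first violation therefore occurs at $i$ by time $L^2$ with probability at most
$$\zeta^{-w}\big(\zeta^{|i|+1}+CL^2w\,\zeta^{w/4+2}\big).$$
The sum over $i$ tends to $0$, which proves the claim. All defects then stay to the right of $-11bL$. Taking $b$ large gives (B1).

**(B3).** If $A(x)\subset[-L,L]$, there are at most $CL^2$ particles. So in the inner limit we may take $s=0$. We may also assume that $t$ is large. Put $h=\lceil t^{1/100}\rceil$.

At each of the times $L^2,\dots,hL^2$, given the past, the interval $[-hL,hL]$ contains at most $Ch$ particles with probability at least $1/2$, by (10). By (B1) and the proof of (2), no particle leaves this interval by time $hL^2$, except with probability $Ce^{-\sqrt h/C}$. Up to an error of that order, we thus reach a state with at most $Ch$ particles in total, all in $[-hL,hL]$.

If $\tau>tL^2$, then three of these particles in the odd case, or two in the even case, survive for a further time $tL^2/2$. When two walks come within distance $R$, their clock rings within an almost surely finite time. So whp the survivors keep their order for time $tL^2/4$.

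By Donsker's theorem and (E3), the limiting probabilities are at most $Ch^6t^{-3/2}\le Ct^{-1.4}$ and $Ch^3t^{-1/2}\le Ct^{-0.4}$ respectively. This proves (B3).

**Conclusion.** By Corollary 8, all scales $\ge L_0$ are good for small $s$. Then (D2) gives the survival bound.

Apply (E4) with one particle at $i$ and one at $j$. The dual product equals $1$ after extinction, and is always at least $-1$. Therefore
$$E[u_i(1-u_j)+u_j(1-u_i)](t)=\tfrac12\big(1-E[y_i(t)y_j(t)]\big)\le P(\text{survival to time }t)\le t^{-1/2+o(1)}.$$
This proves Theorem 2. ∎

## References

[ABL] O. Angel, N. Berestycki, V. Limic. Global divergence of spatial coalescents. *Probab. Theory Related Fields* 152 (2012).

[ALM] E. Andjel, T. Liggett, T. Mountford. Clustering in one-dimensional threshold voter models. *Stochastic Process. Appl.* 42 (1992).

[BEM] J. Blath, A. Etheridge, M. Meredith. Coexistence in locally regulated competing populations and survival of branching annihilating random walk. *Ann. Appl. Probab.* 17 (2007), 1474–1507.

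[BMSV] S. Belhaouari, T. Mountford, R. Sun, G. Valle. Convergence results and sharp estimates for the voter model interfaces. *Electron. J. Probab.* 11 (2006), 768–801.

[BN] M. Balázs, A. L. Nagy. Dependent double branching annihilating random walk. arXiv:1501.00739.

[CD] J. T. Cox, R. Durrett. Hybrid zones and voter model interfaces. *Bernoulli* 1 (1995).

[CDP] J. T. Cox, R. Durrett, E. Perkins. Voter model perturbations and reaction diffusion equations. *Astérisque* 349 (2013).

[CH] Y.-T. Chen, M. Hammer. Coexistence and duality in competing species models. arXiv:1802.10476.

[CMP] J. T. Cox, M. Merle, E. Perkins. Coexistence in a two-dimensional Lotka–Volterra model. *Electron. J. Probab.* 15 (2010), 1190–1266.

[CP] J. T. Cox, E. Perkins. Survival and coexistence in stochastic spatial Lotka–Volterra models. *Probab. Theory Related Fields* 139 (2007).

[CT] J. Cardy, U. Täuber. Field theory of branching and annihilating random walks. *J. Stat. Phys.* 90 (1998), 1–56.

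[DS] R. Durrett, R. Schonmann. The contact process on a finite set II. *Ann. Probab.* 16 (1988).

[G] D. Grabiner. Brownian motion in a Weyl chamber, non-colliding particles, and random matrices. *Ann. Inst. H. Poincaré Probab. Statist.* 35 (1999).

[NP] C. Neuhauser, S. Pacala. An explicitly spatial version of the Lotka–Volterra model with interspecific competition. *Ann. Appl. Probab.* 9 (1999), 1226–1259.

[NRS] C. Newman, K. Ravishankar, R. Sun. Convergence of coalescing nonsimple random walks to the Brownian web. *Electron. J. Probab.* 10 (2005).

[PW] C. Pokalyuk, A. Wakolbinger. Maintenance of diversity in a hierarchical host–parasite model with balancing selection and reinfection (also titled *Maintenance of diversity in a parasite population capable of persistence and reinfection*). arXiv:1802.02429.

[SS1] A. Sturm, J. Swart. Voter models with heterozygosity selection. *Ann. Appl. Probab.* 18 (2008), 59–99.

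[SS2] A. Sturm, J. Swart. Tightness of voter model interfaces. *Electron. Commun. Probab.* 13 (2008).

[Su] A. Sudbury. The branching annihilating process: an interacting particle system. *Ann. Probab.* 18 (1990).

[SV] J. Swart, K. Vrbenský. Numerical analysis of the rebellious voter model. arXiv:0911.1266.

[Sw] J. Swart. Noninvadability implies noncoexistence for a class of cancellative systems. arXiv:1211.7178.
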